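\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb}

\newcommand{\C}{{\mathbf C}}
\newcommand{\Q}{{\mathbf Q}}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\F}{{\mathbf F}}
\newcommand{\p}{\partial}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\ff}{{\mathfrak f}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\fl}{{\mathfrak l}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\cA}{{\cal A}}
\newcommand{\cD}{{\cal D}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cN}{{\cal N}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cR}{{\cal R}}
\newcommand{\Iad}{I_{\rm ad}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\bp}{\textit{Proof.} }
\newcommand{\ep}{\ \rule{1.5mm}{2.5mm}\medskip}

\newtheorem{theo}{Theorem}
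\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}

\begin{document}

\title{Finitely generated simple\\ Lie algebras of differential operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the structure of the finitely generated simple complex Lie
algebras of linear differential operators, with smooth matrix
coefficients and in any number of variables. Such an algebra is
finite-dimensional, or is dense in one of Cartan's four algebras of
formal vector fields, or comes from a simple associative algebra $R$. In
the last case it is $[R,R]$ modulo its center, or the derived algebra of
the skew elements of $R$ for an involution. No grading, transitivity or
bound on the orders is assumed. It follows that, if the Lie algebra
satisfies no polynomial identity, all its derivations and automorphisms
are induced by the associative structure.
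\end{abstract}

\section{Introduction}

In \cite{Ca}, E.~Cartan found the four infinite simple series of Lie
algebras of vector fields: general, divergence-free, Hamiltonian and
contact. The theorems of Shanks and Pursell \cite{SP} and of Takens
\cite{Ta} then showed how much of the geometry is encoded in the bracket
of vector fields. Grabowski and Poncin \cite{GP1,GP2} carried these
results over to the Lie algebra $\cD(M)$ of all differential operators on
a manifold. Their formulas show that the bracket of $\cD(M)$ remembers
the composition of operators. For instance, every Lie derivation of
$\cD(M)$ is an associative derivation.

This leads to Cartan's question for operators of arbitrary order: which
simple Lie algebras consist of differential operators? Besides algebras
of vector fields, there are the algebras that Herstein \cite{Her}
attached to simple associative rings. The Weyl algebra modulo constants
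and Feigin's $\mathfrak{sl}(\lambda)$ \cite{Fe} are examples. It has been
observed that the known higher-spin algebras of field theory also come
from associative algebras, although their definition does not require it
\cite[Sect.~2.1]{BPST}.

The classification theorems that we know of assume additional structure.
Mathieu treated graded simple algebras of polynomial growth \cite{M1}
and, under hypotheses on a filtration, simple algebras of linear growth
\cite{M2}. De Sole and Kac \cite{DK} studied conformal algebras of
ordinary differential operators normalized by a Virasoro element, and
Buzaglo and Ingalls \cite{BI} algebras of vector fields on curves. The
statement closest to ours is due to Bahturin, Baranov and Zalesski
\cite{BBZ}: in characteristic zero, infinite-dimensional simple Lie
subalgebras of \emph{locally finite} associative algebras are of
Herstein's type (see \cite{Hen} for positive characteristic). Its proof
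relies on finite-dimensional subalgebras, which are not available here.

The present paper proves that, among finitely generated algebras, the
constructions of Cartan and Herstein are the only sources of examples. An
infinite-dimensional finitely generated simple Lie algebra of
differential operators either is dense in one of Cartan's algebras, or is
the Herstein algebra of a simple associative algebra
(Theorem~\ref{main}). In the second case the behavior of derivations
found in \cite{GP2} for $\cD(M)$ always occurs (Corollary~\ref{der}).

The associative algebra has to be constructed, since in general it is not
the one generated by the given operators. We obtain it as a ``square
root'' of the adjoint representation, by reduction modulo $p$ and the
classification of simple modular Lie algebras. An estimate of Hilbert
series then shows that the associative product can be expressed by
brackets with denominators, and a polynomial identity removes the
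denominators. Passing through large primes is familiar for Weyl algebras
\cite{BK}. Our use of the classification is modeled on Weisfeiler's strong
approximation theorem \cite{We}, and the final identity is in the spirit
of Razmyslov's polynomials \cite{Ra} and Zelmanov's tetrad eaters
\cite{Ze}.

\section{Notations and definitions}

Until the last section, $\fg$ is an infinite-dimensional simple complex
Lie algebra generated by $r$ differential operators, which act on the
sections of a complex vector bundle of rank $\nu$ over a smooth manifold
of dimension $n$. Put $\cD_n=\C[[t_1,\dots,t_n]][\p_1,\dots,\p_n]$. Since
$\fg$ is simple, Taylor expansion at a suitable point embeds it in
$M_\nu(\cD_n)$.

By transposition, $\cD^e=M_{\nu^2}(\cD_{2n})$ contains
$M_\nu(\cD_n)\otimes M_\nu(\cD_n)^{\rm op}$. The $\ad t_i$ are locally
nilpotent, so two-sided multiplication extends to an action of $\cD^e$ on
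$M_\nu(\cD_n)$. Hence the unital algebra $E\subset\End\fg$ generated by
$\ad\fg$ is a quotient of the subalgebra of $\cD^e$ generated by the
$x\otimes1-1\otimes x$, $x\in\fg$. It is primitive, hence prime.

The algebra $E$ has subexponential growth. Indeed, a product of $m$
elements of a fixed finite subset of $\cD^e$ is a combination of matrix
units times terms $\varphi\,\p^\alpha$, where $|\alpha|=O(m)$ and
$\varphi$ is a monomial of degree $m$ and total order $O(m)$ in the
derivatives of finitely many series. There are $e^{o(m)}$ such terms.

Let $\ff$ be the free Lie algebra on $x_1,\dots,x_r$, mapped onto $\fg$.
Let $U=\C\langle x_1,\dots,x_r\rangle$ be its enveloping algebra, with
coproduct $\Delta$, antipode $*$ and augmentation ideal $U^+$. We denote
by $U_i$ the span of the products of at most $i$ elements of $\ff$. The
degree in the letters $x_i$ will be called \emph{length}. Fix
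$w_i\in[\ff,\ff]$ such that $x_i=w_i$ in $\fg$.

An \emph{ideal of $U$} will always be two-sided, proper, and contain the
$x_i-w_i$. Thus the image of $\ff$ modulo any ideal is perfect. The ideal
$U^+$ is called \emph{trivial}. We set
\[
\Iad=\ker(U\to E),\qquad
I\vee J=\ker\big(U\xrightarrow{\ \Delta\ }U/I\otimes U/J\big).
\]
\emph{Regular} means not a zero divisor, and $Q(A)$ is the simple
Artinian ring of fractions of a prime Goldie ring $A$. Recall that every
nonzero ideal of $A$ contains a regular element.

\section{Wronskians and short ideals}

We begin with the associated variety of $\Iad$. For locally finite Lie
algebras, such varieties are studied in \cite{PP}.

\begin{prop}\label{alt}
Either $\fg$ has a proper subalgebra of codimension at most $4n$, or
there is $k$ such that $x_i^k\in U_{k-1}+\Iad$ for all $i$.
\end{prop}

\bp For the filtration by the $U_i$, the algebra $\gr E$ is a quotient of
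$S(\fg)$ of countable dimension. If the second alternative fails, some
$x_i$ is not nilpotent in it, so it has a $\C$-point
$0\ne\chi\in\fg^*$. The radical of the form $\chi([\cdot,\cdot])$ is a
subalgebra, which is proper because $\fg$ is perfect. Suppose that its
codimension is at least $\ell=4n+1$. Choose $y_a,z_a\in\fg$,
$1\le a\le\ell$, with $\chi([y_a,z_b])=\delta_{ab}$. Let $q\ge1$ bound
their orders in $\cD^e$.

List the $d=\binom{m+\ell}{\ell}$ multi-indices of size at most $m$ as
$\alpha_1,\dots,\alpha_d$, and put
\[
{\cal W}(P_1,\dots,P_d)=\sum_{\pi}\sgn\pi\prod_{i=1}^d
(\ad y)^{\alpha_i}(P_{\pi(i)}).
\]
The symbol of degree $\sum|\alpha_i|$ of
${\cal W}(z^{\alpha_1},\dots,z^{\alpha_d})\in U(\fg)$ is
$\det\big((\ad y)^\alpha z^\beta\big)\in S(\fg)$. This determinant does
not change if $z$ is replaced by $z-\chi(z)$. At $\chi$ the matrix then
becomes triangular, with diagonal entries $\alpha!$. So
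${\cal W}(z^{\alpha_1},\dots,z^{\alpha_d})$ is nonzero in $E$, and hence
in $\cD^e$.

On the other hand, consider ${\cal W}$ on all operators of order at most
$qm$ in $\cD^e$. Each of its coefficients is a combination of
determinants $\det(\lambda_i(P_l))$. Here $\lambda_i(P)$ is a partial
derivative of a coefficient of $P$, and the orders of these $d$
derivatives add up to at most $2qmd$. At least $d/2$ of them have order
at most $4qm$, and there are only $O(m^{4n})$ such functionals. For large
$m$ two of the $\lambda_i$ coincide, so ${\cal W}=0$, a contradiction.\ep

\emph{From here to the end of Section~\ref{sectriple} we assume the
second alternative.} Fix $k$, and $C\ge k$ such that $\Iad$ is
\emph{short} in the following sense: it contains elements
\begin{equation}\label{short}
x_i^k-u_i\quad(1\le i\le r),\qquad u_i\in U_{k-1}\text{ of length at most }C.
\end{equation}
Put $j=3rk$. Give a homogeneous element of $\ff$ the weight
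$\text{length}+C$, and filter $U$ by the total weight of products of such
elements. The associated graded algebra is $S(\ff)$. Let $h_I(t)$ be the
Hilbert series of $\gr(U/I)$ for this filtration, regarded as a function
of $t\in(0,1)$. It is finite on $(0,1)$ exactly when $U/I$ has
subexponential growth, and bounded exactly when $U/I$ is
finite-dimensional. Clearly $h_{I^*}=h_I$, and $h_I\le h_J$ if
$J\subset I$.

\begin{lem}\label{hilb}
(i) If $I\vee J$ contains a short ideal, then $I$ and $J$ are short.\\
(ii) Modulo relations (\ref{short}) we have $U=U_j$. This also holds
over a field of characteristic $p>j+1$.\\
(iii) If $I$ and $J$ are short, then
$4^{-j}h_Ih_J\le h_{I\vee J}\le h_Ih_J$.
\end{lem}

\bp (i) Take a linear form $\lambda$ on $U/J$ with $\lambda(1)=1$. Then
$(1\otimes\lambda)\Delta(x_i^k-u_i)$ lies in $I$ and again has the form
(\ref{short}).

(ii) Work modulo an $\ff$-stable ideal of $S(\ff)$ containing the
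$x_i^k$. If $x^k=0$ and $\delta$ is a derivation, then
$x^{k-a}(\delta x)^{2a-1}=0$ by induction on $a$ (Ritt's lemma). Hence
$[x_i,v]^{2k-1}=0$ for all $v\in\ff$. Every $v\in\ff$ has the form
$\sum c_ix_i+\sum[x_i,v_i]$, so $v^{j+1}=0$. By polarization, the ideal
contains $S^{j+1}(\ff)$. This gives (ii).

(iii) The upper bound holds because $\Delta$ respects weights. The weight
of $u_i$ is at most $kC$, which is less than that of $x_i^k$. By the
argument of (ii), the weight-graded ideals $\gr I$ and $\gr J$ contain
$S^{j+1}(\ff)$. The graded dual of $S(\ff)$ is a polynomial ring, in
which $X=(\gr I)^\perp$ and $Y=(\gr J)^\perp$ therefore consist of
polynomials of degree at most $j$. The space $\gr(I\vee J)^\perp$
contains $XY$. Leading monomials multiply, and a monomial of degree at
most $2j$ has at most $4^j$ factorizations into two monomials. Counting
leading monomials in each weight gives the lower bound.\ep

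\section{Reduction modulo $p$}

Let $F\supset\C$ be a field with finitely many commuting $\C$-linear
derivations $\p_i$, and let $D(F)$ be the skew field of fractions of the
Ore extension $F[\p_1,\p_2,\dots]$. We call a $\C$-algebra
\emph{representable} if it embeds in some $M_d(D(F))$, unitally if it has
a unit. For instance, $M_\nu(\cD_n)$ is representable.

\begin{lem}\label{goldie}
The class of finitely generated prime representable unital algebras of
subexponential growth is stable under opposites and tensor products.
Every algebra $A$ in it is left and right Goldie, and $Q(A)$ is
representable.
\end{lem}

\bp Formal adjoints give $D(F)^{\rm op}\simeq D(F)$, and
$D(F)\otimes D(F')$ embeds in $D({\rm Frac}(F\otimes F'))$. A tensor
product of prime algebras over an algebraically closed field is prime
\cite{Be}. This proves the first claim.

The Goldie property is an instance of results of Irving and Small
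\cite{IS}; here is a proof. The chain conditions on annihilators are
inherited from $M_d(D)$, where $D=D(F)$. Take $0\ne c\in A$ of minimal
rank. By primeness we may assume $c^2\ne0$. All nonzero elements of $cAc$
have the same kernel and image as $c$, so $cAc$ is a domain. It contains
no free subalgebra on two generators, so it is Ore. Given a direct sum of
nonzero right ideals $J_1,\dots,J_m$, choose $0\ne a_i\in J_ic$. These
elements are independent over $cAc$, and the pairing
$cA\times Ac\to cAc$ is nondegenerate. Hence there are $b_i\in cA$ with
$b_ia_l\ne0$ exactly when $i=l$. This forces $m\le d$. Left ideals are
treated in the same way.

Finally, $A$ acts faithfully on some composition factor of the
$(A,D)$-bimodule $D^d$. The $A$-torsion of this factor is a sub-bimodule
killed by one regular element, so it is zero. Thus regular elements act
bijectively, and the action extends to $Q(A)$.\ep

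\begin{lem}\label{Erep}
The algebra $E$ is representable.
\end{lem}

\bp Let $\cM\subset\Hom(\fg,M_\nu(\cD_n))$ consist of the restrictions to
$\fg$ of the elements of $\cD^e$. It is a finitely generated left
$\cD_{2n}$-module with a commuting right action of $E$. Every nonzero
$E$-stable subspace of $\cM$ is a faithful $E$-module, since the common
kernel of its elements is a proper ideal of $\fg$.

Let $\fp$ be maximal among the annihilators in
$\cO=\C[[t_1,\dots,t_{2n}]]$ of nonzero elements of $\cM$. It is prime.
Put $F={\rm Frac}(\cO/\fp)$ and $\cN=\{v\in\cM_\fp:\fp v=0\}\ne0$.
Complete regular parameters $\tau_1,\dots,\tau_c$ of $\cO_\fp$ by some of
the $t_i$ to a system with invertible Jacobian. Denote the dual
derivations by $\p_{\tau_1},\dots,\p_{\tau_c},\p_1,\dots,\p_e$. By
Kashiwara's lemma, an $F[\p_1,\dots,\p_e]$-submodule $\cN'$ of $\cN$
generates the submodule $\bigoplus\p_\tau^\alpha\cN'$ of $\cM_\fp$. Hence
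$\cN$ is Noetherian over $F[\p_1,\dots,\p_e]$. Its nonzero $E$-stable
$F$-subspaces are still faithful.

If $\cN$ is torsion-free over $F[\p_1,\dots,\p_e]$, then $E$ acts
faithfully on the finite-dimensional space $D(F)\otimes\cN$ and we are
done. Otherwise replace $\cN$ by its torsion submodule. After a linear
change of the $\p_i$, its generators are killed by operators monic in
$\p_e$. So it is finitely generated over $F[\p_1,\dots,\p_{e-1}]$, and we
conclude by induction on $e$.\ep

\begin{prop}\label{rf}
Every finitely generated unital subring of $M_d(D(F))$ has a nonzero
finite-dimensional representation over $\overline\F_p$, for some prime
$p$.
\end{prop}

\bp (i) We first show that a finitely generated differential ring $\cR$,
which is a domain of characteristic zero, maps to a nonzero finite
differential ring of prime characteristic. We use induction on the number
$e$ of derivations, the case $e=0$ being clear.

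Replace $\cR$ by its image in the quotient of $\cR\otimes\Q$ by a maximal
differential ideal. Recall Kolchin's extension theorem \cite{Ko,Ro}. If a
differential domain is finitely generated over a differential subring
$\cR_0\supset\Q$, there is $0\ne g\in\cR_0$ such that every differential
homomorphism from $\cR_0$ to a differentially closed field extends,
provided it does not kill $g$. If $u\in\cR$ were differentially
transcendental, we could thus specialize it to a polynomial in
$\Q[t_1,\dots,t_e]$, against the maximality of the ideal.

So each generator $u$ satisfies a differential equation over $\Q$. Take
one of minimal order $q$, and then of minimal degree. Its linearization
at $u$ has nonzero symbol of order $q$. After a change of the derivations
by ${\rm GL}_e(\Z)$, all these symbols contain the pure power of $\p_e$.
Applying $\p_e$ expresses $\p_e^{q+1}u$ rationally through the
derivatives of $u,\dots,\p_e^qu$ with respect to
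$\p'=(\p_1,\dots,\p_{e-1})$. After inverting one element, $\cR$ is
therefore finitely generated as a $\p'$-ring.

By induction there is a $\p'$-homomorphism $\cR\to G$, with $G\ne0$ a
finite $\F_p$-algebra. The functor
$P\mapsto\Hom_{\p'}(\cR,G\otimes P)$ on commutative $\F_p$-algebras is
represented by a finitely generated algebra $P_0\ne0$. Let $\varphi$ be
the universal homomorphism. Then $\varphi+\varepsilon\,\varphi\p_e$ is a
point with values in $P_0[\varepsilon]/(\varepsilon^2)$. So
$\varphi\p_e=(1\otimes\delta)\varphi$ for a derivation $\delta$ of $P_0$.
The $p$-th powers of the elements of a maximal ideal of $P_0$ generate a
proper $\delta$-stable ideal of finite index. This proves the claim.

(ii) Let $\Psi(\cR)=\cR((\p_1^{-1}))\cdots((\p_e^{-1}))$ be the ring of
formal pseudo-differential operators. It is functorial in the
differential ring $\cR$, and an operator with invertible leading
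coefficient is invertible in it. So the given subring lies in
$M_d(\Psi(\cR))$ for a finitely generated differential ring
$\cR\subset F$. By (i) it maps to $M_d(\Psi(G))$ with $G$ finite of
characteristic $p$. For suitable $a>b$, the elements
$\zeta_i=\p_i^{p^a}-\p_i^{p^b}$ are central in $\Psi(G)$, which is then
finite-dimensional over $\F_p((\zeta_1^{-1}))\cdots((\zeta_e^{-1}))$. We
obtain a matrix representation over this field. Its entries generate a
finitely generated commutative ring, which we specialize to
$\overline\F_p$.\ep

We use this as follows. Let $k_0\subset\C$ be a countable subfield over
which all data under consideration are defined. Write it as an increasing
union of finitely generated rings $\Lambda_m$. A \emph{reduction} of an
ideal $I$ consists of homomorphisms
$\Lambda_m\to\kappa_m=\overline\F_{p_m}$ and nonzero finite-dimensional
$\kappa_m\langle x_1,\dots,x_r\rangle$-modules $V_m$, such that every
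element of $I$ with coefficients in $k_0$ kills $V_m$ for large $m$.
Necessarily $p_m\to\infty$.

A nonprincipal ultraproduct of the $\kappa_m$ is algebraically closed,
contains $k_0$ and has the cardinality of the continuum. We identify it
with $\C$ over $k_0$. The ultraproduct $V_\infty$ of the $V_m$ is then a
$U$-module killed by $I$. We often drop the index $m$, and statements in
characteristic $p$ are meant for large $m$.

\section{Square roots of the adjoint representation}

A \emph{root} is a nontrivial ideal $I$ with $\Iad\subset I\vee I^*$. For
a root $I$ we write
\[
B=U/I,\qquad B'=U/I^*\simeq B^{\rm op},\qquad T=B\otimes B',
\]
and denote by $\fh$ the image of $\ff$ in $B$. The algebra $T$ acts on
$B$ by $(f\otimes g)v=fvg^*$, and $\Delta$ turns this into the adjoint
action.

A Lie element of $\Iad$ is a scalar in $B$, and $\fh$ is perfect and
nonzero. Hence
\begin{equation}\label{hg}
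\fh/(\fh\cap\C)\simeq\fg,\qquad \Iad=I\vee I^*,\qquad E\subset T,
\end{equation}
and every proper ideal of $\fh$ consists of scalars. By Lemma~\ref{hilb},
$I$ is short and
\begin{equation}\label{dens}
h_I^2\le4^jh_{\Iad}.
\end{equation}
In particular $B$ has subexponential growth. If $T$ contains a free
$E$-module of rank $d$, then $d\,t^ch_{\Iad}(t)\le h_I(t)^2$ for some
$c$. Letting $t\to1$ gives $d\le4^j$. Since $E$ is Goldie by
Lemmas~\ref{goldie} and \ref{Erep}, we get that
\begin{equation}\label{fin}
T\otimes_EQ(E)\text{ and }Q(E)\otimes_ET\text{ have finite length over }Q(E).
\end{equation}

In characteristic $p$, call a module \emph{short} if $U_j$ has the same
image in its endomorphisms as $U$. By Lemma~\ref{hilb}(ii), reductions of
short ideals consist of short modules.

\begin{lem}\label{cliff}
Let $L$ be a finite-dimensional Lie algebra over $\overline\F_p$, with
$p$ large compared with $j$.\\
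(i) A short simple $L$-module, restricted to an ideal $N$, is a direct
sum of isomorphic simple modules.\\
(ii) If $L$ is simple and its adjoint module is short, then $L$ is
classical, i.e.\ a Chevalley algebra modulo its center.
\end{lem}

\bp (i) Let $V$ be the module, $\cA\subset\End V$ the unital algebra
generated by $N$, and $J$ its radical. As $L$ acts on $\cA$ by
derivations, $LJ^aV\subset J^{a-1}V$. If $J^{j+1}\ne0$, then
$V=U_jJ^{j+1}V\subset JV$, which is absurd. So $J^{j+1}=0$.

Let $\delta$ be a derivation of $\cA$. Applying $\delta^{j+1}$ to
$a_0\cdots a_j=0$, where $a_i\in J$, gives
$(j+1)!\,\delta a_0\cdots\delta a_j\in J$. Thus the ideal $J+\delta J$ is
nilpotent, and $\delta J\subset J$. So $JV$ is a proper submodule, and
$J=0$. Derivations kill central idempotents, hence $\cA$ is simple.

(ii) By the classification theorem (see \cite{PS}), a simple Lie algebra
in characteristic $p>5$ is classical or of filtered Cartan type. In the
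latter case the standard filtration has $L_{(-2)}=L\ne L_{(0)}$ and
$L_{(p-2)}\ne0$. Then $L=U_jL_{(p-2)}\subset L_{(p-2-2j)}$, which is
impossible.\ep

\begin{prop}\label{root}
There is a root $I$ such that $U/I$ is prime and representable.
\end{prop}

\bp (i) Embed $\fg$ in some $M_\nu(D(F))$. Apply Proposition~\ref{rf} to
the ring generated by $\Lambda_m$, the $x_i$, and the elements occurring
in a relation $\sum a_lx_{i_l}b_l=1$, and take a simple representation.
The $x_i$ generate in it a nonzero perfect Lie algebra over $\kappa_m$.
Let $S_m$ be a simple quotient of this Lie algebra. An element of $\Iad$
with coefficients in $\Lambda_m$ kills all Lie monomials in the $x_i$,
so it kills $S_m$. Thus $(S_m)$ is a reduction of $\Iad$, and $S_m$ is
classical by Lemma~\ref{cliff}.

The homomorphism $\fg\to S_\infty$ is nonzero, so $\dim S_m$ is
unbounded. Passing to a subsequence, $S_m$ is $\mathfrak{sl}(W_m)$ modulo
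scalars, $\mathfrak{so}(W_m)$ or $\mathfrak{sp}(W_m)$, of a fixed type
and with $\dim W_m\to\infty$. Lift the $x_i$ to $\End W_m$ and replace
the lifts by their values under the $w_i$. The new lifts satisfy
$x_i=w_i$.

(ii) Let $I_0$ be the ideal of elements of $U$ acting with finite rank on
$W_\infty$. It is nontrivial: finitely many operators of finite rank
generate a finite-dimensional algebra, whereas the image of $\ff$ modulo
scalars is $\fg$. We claim that $I_0$ is a root.

Let $f\in\Iad$ have coefficients in $k_0$. Write
$\Delta f=\sum a_i\otimes b_i$, where $a_1,\dots,a_s$ are independent
modulo $I_0$ and the other $a_i$ lie in $I_0$. Take $v\in W_\infty$ and
$\xi\in(W^*)_\infty$ with $\xi(v)=0$. Put $y=v\otimes\xi$ in the linear
case. In the other cases identify $W^*$ with $W$ and put
$y=v\otimes\xi\mp\xi\otimes v$. Then $f\cdot y$ is a scalar of finite
rank, so $f\cdot y=0$.

Amitsur's lemma \cite{Am} says that operators which are independent
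modulo those of finite rank take, at some vector, values independent
modulo any given finite-dimensional subspace. Fix $\xi$, and apply this
on the common kernel of $\xi$ and the $a_i$, $i>s$. We find $v$ in this
kernel with $a_1v,\dots,a_sv$ independent, in the last two cases even
modulo the span of all $a_i\xi$. Now $f\cdot y=0$ gives $b_i\xi=0$ for
$i\le s$. As $\xi$ is arbitrary, these $b_i$ lie in $I_0^*$. Hence
$f\in I_0\vee I_0^*$.

(iii) By (\ref{fin}), $T_0=U/I_0\otimes U/I_0^*$ acts on the
$Q(E)$-module $T_0\otimes_EQ(E)\supset Q(E)$ of finite length. Since
$Q(E)$ is representable, this gives a homomorphism $T_0\to M_d(D)$, where
$D=D(F')$ for some $F'$, and it is injective on $E$. So $\ff$ acts
nontrivially through one of the two factors. Its image being perfect, it
acts nontrivially on some composition factor of the $(U,D)$-bimodule
$D^d$. The annihilator of this factor is a nontrivial prime ideal with
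representable quotient. It contains $I_0$ or $I_0^*$, so it is a
root.\ep

Let $\fl$ be the perfect Lie algebra over $\kappa=\kappa_m$ with
generators $x_i$ and relations $x_i=w_i$. An \emph{atom} is a nontrivial
finite-dimensional simple $\fl$-module $V$ such that
$\fm(V)=\ker(\fl\to\mathfrak{pgl}(V))$ is a maximal ideal.

\begin{lem}\label{atom}
A reduction of a root by nontrivial simple modules consists of atoms.
There is a number $N_0$, depending only on $j$, such that at most $N_0$
non-isomorphic atoms arising in this way have the same $\fm(V)$.
\end{lem}

\bp (i) Let $I$ be the root. Suppose that, for infinitely many $m$,
$V_m=V'_m\otimes V''_m$ with $\fl$-modules of dimension greater than one.
In the ultraproduct we obtain nontrivial ideals $I',I''$ with
$I\subset I'\vee I''$. They are short. Lie elements of $I$ are scalars
modulo $I'$, so the image of $\ff$ in $U/I'$ has $\fg$ as a quotient.
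Hence $I'\vee I'^*\subset\Iad$ and $h_{\Iad}\le h_{I'}^2$. The same holds
for $I''$. By Lemma~\ref{hilb} and (\ref{dens}),
\[
4^{-j}h_I^2\le h_{\Iad}\le h_{I'}h_{I''}\le4^jh_I.
\]
So $h_I$ is bounded and $B$ is finite-dimensional, a contradiction.

(ii) Let $L$ be the image of $\fl$ in $\End V$, and $Z$ its ideal of
scalars. Let $N$ be minimal among the ideals strictly containing $Z$. By
Lemma~\ref{cliff}, $V=V'\otimes V''$ with $N$ generating $\End V'$. As
$L$ normalizes $\End V'$, we have $x_i=x_i'\otimes1+1\otimes x_i''$.
Replacing $x_i',x_i''$ by $w_i(x'),w_i(x'')$ makes $V'$ and $V''$ into
$\fl$-modules. By (i), $N$ generates $\End V$.

Suppose that $N/Z$ is abelian. Then $[a,b]=1$ for some $a,b\in N$, and
$(\ad a)^3L=0$. As $V$ is short, $(\ad a)^{2j+1}$ kills $\End V$. But it
sends $b^{2j+1}$ to $(2j+1)!\ne0$. So $N/Z$ is not abelian.

The module $\End V$ is a reduction of $\Iad$, so $N/Z$ is a short simple
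$L$-module. By Lemma~\ref{cliff}(i), $S=N/Z$ is a simple Lie algebra. An
element of $L$ centralizing $S$ commutes with $[N,N]+Z=N$, so it is a
scalar. Thus $S\subset L/Z\subset\Der S$. For $p>3$ the algebra
$\Der S/S$ is solvable (a consequence of the classification, see
\cite[Sect.~2]{BMP}). Since $L$ is perfect, $L/Z=S$. So $V$ is an atom,
and $S$ is classical by Lemma~\ref{cliff}(ii).

(iii) For $p>3$, the universal central extension of $S$ is the Lie
algebra $\mathfrak s$ of the simply connected group \cite{vdK}. The map
$\fl\to S$ has a unique lift to $\mathfrak s$, and $V$ is a
$\mathfrak s$-module. The eigenvalues of $\ad h_\alpha$ on $\End V$ are
residues of integers in $[-3j,3j]$, because $V$ is short. So
$e_\alpha^{2j}=0$ on $V$ for all roots $\alpha$, if $p>7j$. It follows
that $h_\alpha$ has an eigenvalue in $\F_p$, so that the scalar
$h_\alpha^p-h_\alpha$ vanishes and $V$ is restricted.

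By Curtis' theorem \cite{Cu}, $V$ comes from a simple module of the
group, with some highest weight $\lambda$. Since $V$ is short, the
difference $\lambda+\lambda^*$ of its highest and lowest weights is a sum
of at most $j$ roots. Hence $|\lambda|\le j\max|\alpha|$. Fundamental
weights have nonnegative scalar products, and their lengths satisfy
$|\omega_i|^2\ge\frac14\min(i,\ell+1-i)\max|\alpha|^2$ in the four
classical series of rank $\ell$. So the number of possible $\lambda$ is
bounded independently of the root system.\ep

\section{Diagonal submodules and fractions}

For a finite-dimensional $\fl$-module $V$, let $\Sigma(V)$ be the set of
maximal ideals of $\fl$ containing the kernel of $V$. It is empty only if
$\fl$ acts trivially, and it equals $\{\fm(V)\}$ for an atom. If $Z$ is a
subquotient of $V\otimes V'$ or $V\oplus V'$, then
$\Sigma(Z)\subset\Sigma(V)\cup\Sigma(V')$. If $\Sigma(V)$ and
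$\Sigma(V')$ are disjoint, the two kernels are comaximal, so $\fl$ maps
onto the product of its two images. In particular, the tensor product of
two atoms with different maximal ideals is simple and determines them. We
write $\boxtimes$ for outer tensor products, and embed $\fl$ diagonally
in $\fl\oplus\fl$.

\begin{lem}\label{diag}
Let $X=X_1\boxtimes X_2$, where $X_1,X_2$ are atoms with different
maximal ideals $\fm_1,\fm_2$. Let $Y$ be a finite-dimensional
$\fl\oplus\fl$-module whose composition factors are of the form
$Y_1\boxtimes Y_2$, with non-isomorphic atoms $Y_1,Y_2$. Then every
$\fl$-linear map $X\to Y$ commutes with all $f\otimes g+g\otimes f$,
where $f,g\in U(\fl)$.
\end{lem}

\bp Let $X'=X_2\boxtimes X_1$. The flip $X\to X'$ commutes with symmetric
tensors. So it suffices to prove that restriction
\[
\Ext^i_{\fl\oplus\fl}(X\oplus X',Y)\longrightarrow\Ext^i_\fl(X,Y)
\]
is bijective for $i=0$ and injective for $i=1$. By the five lemma we may
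take $Y=Y_1\boxtimes Y_2$. If $\Hom_\fl(X,Y)\ne0$, then
$\{\fm(Y_1),\fm(Y_2)\}=\{\fm_1,\fm_2\}$, so $Y$ is $X$ or $X'$. This
settles $i=0$.

By the K\"unneth formula, $\Ext^1_{\fl\oplus\fl}(X,Y)\ne0$ requires
$Y_1\simeq X_1$ or $Y_2\simeq X_2$, and similarly for $X'$. As
$Y_1\not\simeq Y_2$, at most one of $X,X'$ contributes. By symmetry we
may assume that it is $X$, and that $Y_2\simeq X_2$. Put
$H_a=X_a^*\otimes Y_a$.

A class restricting to zero is an extension of the trivial module by
$H_1\boxtimes H_2$ in which $1$ lifts to an $\fl$-invariant vector $v$.
The submodule generated by $v$ is a quotient of the bimodule $U(\fl)$,
i.e.\ a finite-dimensional algebra $\cA$. Suppose that $\cA$ has a
nontrivial simple module $Z$. Then $Z\boxtimes Z^*$ is a composition
factor of $H_1\boxtimes H_2$. From $H_2$ we get $\Sigma(Z)=\{\fm_2\}$.
From $H_1$ we get $\fm_1\in\Sigma(Z)$: this is clear if
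$\fm(Y_1)=\fm_1$, and otherwise $Z=H_1$. This is a contradiction. So the
perfect algebra $\fl$ has nilpotent image in $\cA$, hence zero image.
Thus $v$ is invariant under $\fl\oplus\fl$, and the class vanishes.\ep

\emph{From now on $I$ is a root given by Proposition~\ref{root}.} By
Lemma~\ref{goldie}, $B$ and $T$ are prime Goldie. We put $Q=Q(T)$.

\begin{prop}\label{frac}
(i) We have $Q(E)\subset Q$, and $Tt\cap E\ne0$ for every regular
$t\in T$.\\
(ii) No nonzero element of $T$ vanishes on $\fh$.\\
(iii) For all $f,g\in U$, the element $f\otimes g+g\otimes f$ of $T$ lies
in $Q(E)$.
\end{prop}

\bp \emph{Two kinds of regular elements.} Some element of $U^+$ is
regular in $B$, and likewise for $B'$. A module on which it acts
invertibly has no trivial composition factor.

Next, $B\otimes B$, $B'\otimes B'$ and $T$ each contain a regular element
of the form $f\otimes g-g\otimes f$. Indeed, $Q(B)$ is
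infinite-dimensional, so it contains a field $\C(b)$ with $b=fg^{-1}$
transcendental. Since $Q(B)\otimes Q(B)$ is free over the domain
$\C(b)\otimes\C(b)$, the element $(b\otimes1-1\otimes b)(g\otimes g)$ is
regular. This covers $B\otimes B$, $B'\otimes B'$, and $T$ if $I=I^*$. If
$I\ne I^*$, take $g=1$ and $f\in I^*$ regular in $B$. On a
finite-dimensional module $V\otimes V$, such an element maps $S^2V$ to
$\Lambda^2V$, so it is not invertible.

\emph{Reduction of $Q$.} Let $\tilde T=B\otimes B'^{\otimes(N_0+1)}$.
The ring $Q(\tilde T)$ is representable and contains $N_0+1$ copies of
$Q$. Consider its subring generated by the $k_0$-form of $\tilde T$ and
the inverses of the regular elements of this form. Exhaust it by
subrings, each generated by $\Lambda_m$, the generators of $\tilde T$,
and the inverses of finitely many polynomials in these. By
Proposition~\ref{rf} these subrings have finite-dimensional simple
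representations. The inverse of a matrix is a polynomial in it, so each
representation is a tensor product
$V_0\otimes\cdots\otimes V_{N_0+1}$ of simple $\fl$-modules.

By the preceding remarks and Lemma~\ref{atom}, the $V_a$ are atoms, and
$V_1,\dots,V_{N_0+1}$ are pairwise non-isomorphic. So
$\fm(V_a)\ne\fm(V_0)$ for some $a$. Put $X=V_0\boxtimes V_a$; it is simple
under the diagonal $\fl$. If $k_0$ is chosen large enough, then any
finitely many given elements of $Q$ act on $X$ for large $m$, and satisfy
any finitely many given relations. Nonzero elements act nontrivially,
because they generate the unit ideal of $Q$.

(i) If $\varepsilon\in Q$ is an idempotent with
$(1-\varepsilon)\Delta(x_i)\varepsilon=0$ for all $i$, then
$\varepsilon X$ is an $\fl$-submodule. Hence $\varepsilon\in\{0,1\}$. So
$Q$ is simple as an $(E,Q)$-bimodule and as a $(Q,E)$-bimodule. In
particular it has no $E$-torsion, and $Q(E)\subset Q$. By (\ref{fin}),
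$T\,Q(E)$ has finite length over $Q(E)$, so the regular elements of $T$
act bijectively on it. Thus $Q=T\,Q(E)$, and symmetrically $Q=Q(E)\,T$.
Writing $t^{-1}=e^{-1}t'$, with $e\in E$ regular and $t'\in T$, we get
$e=t't$.

(ii) The annihilator $J$ of $\fh$ is a $(T,E)$-sub-bimodule of $T$. If
$J\ne0$, then $QJ=Q$, so $J$ contains a regular element. By (i) it
contains a nonzero element of $E$. This is impossible, since $E$ acts
faithfully on $\fg$.

(iii) The right $Q$-module $M=Q\otimes_{Q(E)}Q$ has finite length, so
$M^c\simeq Q^d$ for some $c,d\ge1$. The left action gives a homomorphism
$\psi:Q\to M_d(Q)$. Let $\iota\in Q^d$ correspond to
$(1\otimes1,0,\dots,0)$. For $\theta\in Q$ we have
$\psi(\theta)\iota=\iota\theta$ if and only if
$\theta\otimes1=1\otimes\theta$. This holds if and only if
$\theta\in Q(E)$, because $Q(E)$ is a direct summand of the right
$Q(E)$-module $Q$.

After reduction, $\psi$ makes $Y=X^d$ an $\fl\oplus\fl$-module, and
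$\iota$ becomes an $\fl$-linear map $X\to Y$. The composition factors of
$Y$ are of the form $Y_1\boxtimes Y_2$, where $Y_1,Y_2$ are reductions of
$I,I^*$. The regular elements found above act invertibly on $Y$. So $Y_1$
and $Y_2$ are nontrivial and non-isomorphic, and by Lemma~\ref{atom} they
are atoms. For $\theta=f\otimes g+g\otimes f$, Lemma~\ref{diag} shows
that $\psi(\theta)\iota-\iota\theta$ acts by zero for large $m$. Hence it
is zero.\ep

\section{Corrections by a triple product identity}\label{sectriple}

Consider the free algebra with involution generated by a skew letter $a$
and by letters $x,x',y,u,u',c_0,\dots,c_{25}$ together with their
adjoints. Write $\hat f=f-f^*$, and set
\[
v=[\hat x,\hat u],\qquad v'=[\hat x',\hat u'],\qquad
\Phi(w)=[\hat y,\;v'wv-vw^*v'],
\]
\[
b=\sum_\pi\sgn\pi\;c_0\,a^{\pi(0)}c_1\,a^{\pi(1)}\cdots
c_{24}\,a^{\pi(24)}c_{25},
\]
where $\pi$ runs over the permutations of $\{0,\dots,24\}$.

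\begin{lem}\label{eater}
The element $\Phi(b)$ lies in the Lie algebra generated by $\hat u$,
$\hat u'$ and the $\hat w$, where $w$ is a word in $a$, the $c_i$, and at
most one of the letters $x,x',y$.
\end{lem}

\bp Adjoin two more letters $p,q$, and consider the elements of degree
one in each of $x,x',y,u,u',p,q$. Attach to the left and right ends of
such a letter $z$ the substitutions $z\mapsto az$ and $z\mapsto-za$,
extended compatibly with $*$. These \emph{end operators} commute. In
$z^*$ the two ends are interchanged. So an end facing left inserts $a$,
and an end facing right inserts $-a$. If two ends face each other in a
monomial, the sum of their operators therefore kills it.

Let $s$ be the right end of $p$, and $s'$ the left end of $q$. Let
$\sigma$ be the sum of the two ends of $u$; it replaces $\hat u$ by
$[a,\hat u]$. Define $\sigma'$ likewise for $u'$. Let $\Theta$ consist of
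the following twelve operators: the six ends of $x,x',y$; the left end of
$p$ and the right end of $q$; the $\sigma+t$ with $t$ an end of $x$; and
the $\sigma'+t$ with $t$ an end of $x'$. Put
\[
P(s)=\prod_{\theta\in\Theta}(s+\theta),\qquad
G=[\hat y,[[v',\hat p],[\hat q,v]]].
\]

In a monomial of $G$, one end of $u$ faces an end $t$ of $x$, so the
other end of $u$ acts as $\sigma+t$. The same holds for $u'$. Hence
$P(s)P(s')$ kills every monomial in which one of $s,s'$ faces an end
different from $s,s'$. Only $v'p+p^*v'$ survives from $[v',\hat p]$, and
only $qv+vq^*$ from $[\hat q,v]$. From their bracket there remain
\[
v'pqv-vq^*p^*v'\qquad\text{and}\qquad p^*v'vq^*-qvv'p.
\]
The last two terms have $s$ and $s'$ as their outer ends, so they are
killed once $\hat y$ is attached. Therefore
\begin{equation}\label{key}
P(s)P(s')\,G=P(s)P(-s)\,\Phi(pq)=\sum_{i=0}^{24}\Phi_i(p\,a^iq),
\end{equation}
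where the $\Phi_i$ are linear maps independent of $p,q$, and
$\Phi_{24}=\Phi$.

When $p,q$ are words in $a$ and the $c_i$, the left side of (\ref{key})
lies in the stated Lie algebra. Write $b=\sum\pm p\,a^{24}q$ by cutting
each monomial at its factor $a^{24}$. For $i<24$ we have
$\sum\pm p\,a^iq=0$, by alternation. Summing (\ref{key}) with these signs
gives $\Phi(b)$.\ep

\begin{prop}\label{closed}
The algebra $B$ satisfies no polynomial identity. If $K\subset B$ is the
image of $\{f\in U:f^*=-f\}$, then $[\fh,K]\subset\fh$.
\end{prop}

\bp (i) If $c$ is central in $B$, the element $v\mapsto cv-vc$ of $T$
vanishes on $\fh$. By Proposition~\ref{frac}(ii), $c$ is a scalar. A
prime algebra with center $\C$ and a polynomial identity is
finite-dimensional, by Posner's theorem. So $B$ has no identity.

(ii) Polarize Lemma~\ref{eater} completely in $a$. Call the resulting
letters, together with the $c_i$, $z_1,\dots,z_N$, and take them all
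skew. Then $\hat b$ is a multilinear polynomial in the $z_i$. It is
nonzero, since the monomials of $b$ begin with $c_0$ and those of $b^*$
with $c_{25}$. We choose values $z_1,\dots,z_N\in\fh$ successively, so
that:
\begin{enumerate}
\item[(a)] $\hat w\in\fh$ for every word $w$ in distinct $z_i$ and at
most one generator $x_l$;
\item[(b)] $\hat b(z_1,\dots,z_N)$ is not a scalar.
\end{enumerate}
Suppose that $z_1,\dots,z_{m-1}$ are chosen, and that
$[\hat b,z_{N+1}]\ne0$ for some values of $z_m,\dots,z_{N+1}$ in $B$. For
$m=1$ this holds by (i). Fixing these values of $z_{m+1},\dots,z_{N+1}$,
the bracket is $\varphi(z_m)$ for some $0\ne\varphi\in T$.

If $z_m$ is the letter of highest index in $w$, then
$\hat w=(f\otimes g+g\otimes f)z_m$, where $w=fz_mg^*$. There are
finitely many such pairs $f,g$. By Proposition~\ref{frac}(iii) there is a
regular $e\in E$ with $(f\otimes g+g\otimes f)e\in E$ for all of them.
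Thus any $z_m\in e\fh$ satisfies (a). As $\varphi e\ne0$,
Proposition~\ref{frac}(ii) gives such a $z_m$ with $\varphi(z_m)\ne0$.
This completes the choice.

(iii) In Lemma~\ref{eater}, take generators for $\hat x,\hat x',\hat y$,
and arbitrary elements of $\fh$ for $\hat u,\hat u'$. Since
$\fh=\sum[x_l,\fh]$, we find that $v'bv-vb^*v'$ normalizes $\fh$ for all
$v,v'\in\fh$. Symmetrizing in $v,v'$, we see that $z=\hat b\in\fh$ has
the property
\[
[\fh,\;v'zv+vzv']\subset\fh\qquad\text{for all }v,v'\in\fh.
\]
The elements $z\in\fh$ with this property form an ideal. By (b) it is all
of $\fh$. In particular $[\fh,v^3]\subset\fh$ for all $v\in\fh$.

(iv) Skew elements of $I$ lie in $I^*$, so the last inclusion also holds
in $A=U/(I\cap I^*)$. Thus $\ff$ acts trivially on the component of
degree three of $\gr A$, for the filtration by the $U_i$. For
$u,v_1,\dots,v_4\in\ff$, consider the four elements
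$v_1\cdots[u,v_i]\cdots v_4$ of $\gr A$. Any three of them add up to
zero, so all vanish. By perfectness, the component of degree four is
zero, and $A$ is the image of $U_3$. The skew part of $U_3$ is spanned by
the $v$ and $v^3$, $v\in\ff$. Hence $[\fh,K]\subset\fh$.\ep

\section{Characterization of the simple Lie algebras of differential operators}

We denote by ${\bf W}_m$, ${\bf S}_m$, ${\bf H}_m$, ${\bf K}_m$ the Lie
algebras of all, divergence-free, Hamiltonian and contact formal vector
fields in $m$ variables, with their formal topology.

\begin{theo}\label{main}
Let $\fg$ be a finitely generated simple complex Lie algebra of linear
differential operators, acting on the sections of a complex vector bundle
over a smooth manifold of dimension $n$. Then, up to isomorphism, one of
the following holds:
\begin{enumerate}
\item[(a)] $\fg$ is finite-dimensional;
\item[(b)] $\fg$ is a dense subalgebra of ${\bf W}_m$, ${\bf S}_m$,
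${\bf H}_m$ or ${\bf K}_m$, with $m\le4n$;
\item[(c)] $\fg$ is the quotient of $[R,R]$ by its center;
\item[(d)] $\fg=[K,K]$, where $K$ is the space of skew elements for an
involution of $R$.
\end{enumerate}
In (c) and (d), $R$ is a finitely generated simple associative algebra,
possibly without unit. It is representable, has subexponential growth,
and satisfies no polynomial identity. Cases (a) and (b) occur exactly
when $\fg$ satisfies a polynomial identity.
\end{theo}

\begin{cor}\label{der}
If $\fg$ satisfies no polynomial identity, every derivation of $\fg$ is
induced by a unique derivation of the associative algebra $R$. Every
automorphism of $\fg$ is induced by an automorphism of $R$ or, in case
(c), by the negative of an anti-automorphism.
\end{cor}

\bp Let $\fg$ be infinite-dimensional, and apply Proposition~\ref{alt}.
In the first alternative, $\fg$ has a maximal subalgebra of codimension
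$m\le4n$. The completion of $\fg$ for the associated filtration is an
infinite-dimensional primitive Lie algebra of formal vector fields in $m$
variables. By Cartan's theorem \cite{Ca,Gu}, it is one of the four
algebras in (b), or the extension of ${\bf S}_m$ or ${\bf H}_m$ by the
dilation field. These extensions are excluded because $\fg$ is perfect.

In the second alternative, take $B,\fh,K$ as above, and let $R$ be the
image of $U^+$ in $B$. Let $J$ be a nonzero ideal of $B$. By
Proposition~\ref{frac}(i), the ideal $J\otimes B'$ of $T$ contains some
$0\ne e\in E$. Then $J\cap\fh\supset e\fh$ does not consist of scalars.
So $J\supset\fh$, and $J\supset R$. As $B=\C+R$ and $R^2=R$, the algebra
$R$ is simple.

The identity $[fg,h]=[f,gh]+[g,hf]$ gives $[R,R]=\sum[x_i,R]$. Suppose
that $I\ne I^*$. Then the image of $I^*$ in $B$ contains $R$. An element
$f\in I^*$ has the same image as $f-f^*$, so $K=R$.
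Proposition~\ref{closed} now gives $\fh=[R,R]$, and (\ref{hg}) gives (c).
Suppose that $I=I^*$. Then $*$ is an involution of $R$, with skew part
$K$, and
\[
\fh\subset[K,K]\subset K\cap[R,R]=\sum[x_i,K]\subset\fh.
\]
Nonzero scalars are not skew, so (\ref{hg}) gives (d).

Finite-dimensional algebras and ${\bf W}_m$ satisfy polynomial identities
\cite{Ra}. In the second alternative, a multilinear identity of $\fg$
would give one of $\fh$. By Proposition~\ref{frac}(ii), applied to one
variable at a time, it would hold on $B$. This contradicts
Proposition~\ref{closed}, and Theorem~\ref{main} is proved.

For the corollary we use the solution of Herstein's Lie map problems
\cite{BBCM}, \cite[Ch.~6]{BCM}. It states that, for a simple algebra $R$
of characteristic zero without polynomial identity, the derivations and
automorphisms of the Lie algebras in (c) and (d) are induced by maps of
$R$ of the kinds listed. A derivation of $R$ inducing zero on $\fg$ sends
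$\fh$ to scalars. It then kills $[\fh,\fh]=\fh$, which generates $R$.
Hence the uniqueness.\ep

\textbf{Remarks}: $1$. All four cases occur. Polynomial vector fields
give (b). The Weyl algebra modulo constants, acting on
${\mathbf R}^n\times{\mathbf R}^n$ by $P\otimes1-1\otimes P^t$, gives
(c). So does $\mathfrak{sl}(\lambda)$ for $\lambda\notin\Z$, whose
subalgebra of skew elements for the principal anti-automorphism gives
(d). In the Weyl example, the operators generate an algebra of
Gelfand--Kirillov dimension $4n$, while $R$ has dimension $2n$.

$2$. Only the embedding $\fg\subset M_\nu(\cD_n)$ was used. The theorem
therefore also covers holomorphic, algebraic and formal coefficients, and
in particular all finitely generated simple Lie subalgebras of the Weyl
algebras. A finitely generated simple real algebra is covered through the
simple summands of its complexification.

$3$. Finite generation is essential to Lemma~\ref{hilb} and
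Proposition~\ref{closed}, and we do not know whether the theorem holds
without it. In case (b) we determine the completion of $\fg$, but do not
list the dense subalgebras that occur. We do not claim that the bound
$4n$ is sharp.

\end{document}
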